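# The Dvoretzky covering problem for convex sets in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Shepp's integral test decides whether random translates of an arbitrary sequence of convex sets cover the $d$-dimensional torus. No assumption is made on their shapes or orientations. We also prove Kahane's capacity criterion for covering an arbitrary analytic set by balls, cubes and several larger classes of convex sets. For non-uniform Poisson intensities, the capacity criterion holds universally if and only if the covering shape is a polytope.

## 1. Introduction

Let $G_1,G_2,\dots$ be nonempty open convex subsets of $\mathbb R^d$ of diameter at most $1/2$. Let $\omega_1,\omega_2,\dots$ be independent and uniform on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. Dvoretzky's problem [Dv] asks when
$$\mathcal L=\limsup_n\,(\omega_n+G_n)$$
almost surely equals $\mathbb T^d$, or contains a given set. Write $|\cdot|$ for volume, and put
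$$K(h)=\exp\sum_n|G_n\cap(G_n+h)|,\qquad h\in[-\tfrac12,\tfrac12)^d\simeq\mathbb T^d. \tag{1.1}$$
For a kernel $K(x,y)$, here $K(x-y)$, the energy of a measure is $I(\nu)=\iint K\,d\nu\,d\nu$. The capacity $\operatorname{Cap}(A)$ is the supremum of $1/I(\nu)$ over probability measures with compact support in $A$.

Our starting point was the sparse sampling model of Barral and Seuret [BS]. Their lower bounds for multifractal spectra rest on a covering of $[0,1]^d$ by cubes around the surviving vertices, obtained with a subexponential loss in the radii. Finding the exact covering condition is a higher-dimensional Dvoretzky problem.

### Previous results

- Billard's second moment method [Bi] gives necessary conditions for covering.
- For $d=1$, Shepp [Sh] proved that the circle is covered if and only if $\int K=\infty$.
- Kahane [Ka] proved that a compact subset of the circle is covered if and only if its capacity is zero. In higher dimensions he solved the problem for homothetic simplices and left balls and cubes open. Partial results are in [EH, BE].
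- Anttila and Myllyoja [AM] extended Kahane's criterion on the line to analytic sets and arbitrary laws for the centres. They left the extension to $\mathbb R^d$ open.
- Zhou [Zh] recently proved Shepp's test for covering the whole of $\mathbb T^d$ by Euclidean balls.

### New results

**Theorem 1.** *For every $d$ and every sequence $(G_n)$ as above,*
$$\mathcal L=\mathbb T^d\ \text{ a.s.}\quad\Longleftrightarrow\quad\int_{\mathbb T^d}\exp\Big(\sum_n|G_n\cap(G_n+h)|\Big)\,dh=\infty .$$

**Theorem 2.** *Assume one of the following.*

*(a) The ratio of diameter to inradius of $G_n$ is bounded. This includes balls, cubes and homothetic copies of any convex body.*

*(b) The $G_n$ are arbitrary, and each is given an independent uniform rotation. In this case each term of (1.1) is averaged over the rotation.*

*(c) The $G_n$ are polytopes with facet normals in a fixed finite set.*

*Then an analytic set $A\subset\mathbb T^d$ is almost surely contained in $\mathcal L$ if and only if $\operatorname{Cap}(A)=0$.*

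Both theorems follow from two-sided estimates for non-covering probabilities (Theorems 3.1 and 4.1, Proposition 5.1).

We next drop translation invariance. A Poisson process of open sets with intensity $\Lambda$ has the kernel
$$K(x,y)=\exp\Lambda\{G:x,y\in G\}. \tag{1.2}$$

**Theorem 3.** *Let $P\subset\mathbb R^d$ be nonempty, bounded, open and convex. The following are equivalent.*

*(i) $P$ is the interior of a polytope.*

*(ii) For every Poisson process of sets $z+rP$, $r>0$, with $\sigma$-finite intensity, a compact set is almost surely covered if and only if its capacity is zero.*

*Moreover, for $d\ge2$ there are a probability measure $\mu$, radii $\rho_n\downarrow0$ and a compact set $E\subset\operatorname{supp}\mu$ with these properties:*

- *$\sum_n\sup_{x\in E}\mu(B(x,\rho_n))^2<\infty$;*
- *$E$ has zero capacity for the kernel $\exp\sum_n\mu(B(x,\rho_n)\cap B(y,\rho_n))$;*
- *with positive probability, Euclidean balls of radii $\rho_n$ with independent $\mu$-distributed centres do not cover $E$.*

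Thus the criterion of [AM] is false in every dimension $d\ge2$.

In the model of [BS], each dyadic cube $I_w\subset[0,1]^d$ of generation $|w|\ge1$ survives independently with probability $q_w=2^{-d(1-\eta)|w|}$, where $0<\eta<1$. Let $C_w$ be the open cube of half-side $r_w$ centred at the lower corner of $I_w$. The $r_w$ are arbitrary and may, for instance, depend on the Gibbs weights.

**Corollary 4.** *An analytic set is almost surely covered infinitely often by the surviving $C_w$ if and only if it has zero capacity for the kernel $\prod_{w:\,x,y\in C_w}(1-q_w)^{-1}$. For $r_w=c\,2^{-\eta|w|}$, the cube $(0,1)^d$ is so covered if and only if $(2c)^d\ge d\eta\log2$.*

We do not know whether Theorem 2 holds with none of the assumptions (a)–(c).

### Method

Cutting Poisson sets into pieces and making the pieces independent can only make covering harder (Lemma 2.2). Zhou uses positive association for a related decoupling. Cutting into dyadic cubes reduces cases (a) and (b) of Theorem 2 to percolation on a tree.

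Arbitrary convex sets have no common hierarchy of scales, so Theorem 1 needs a different argument. We define a probability measure on norms, prove that it is positively associated, and take its "median" ellipsoid as an intermediate scale. With a third moment bound, this shows that the best constant $R$ in the desired estimate satisfies $R\le\max(C,R/2)$.

## 2. Preliminaries

The letters $c,C$, with or without indices, denote positive constants depending only on $d$, except for $c$ in Corollary 4.

For a Poisson process of open sets ("grains") with $\sigma$-finite intensity $\Lambda$, let $U$ be the uncovered set, and put
$$u(E)=\mathbb P(U\cap E\ne\emptyset).$$
The kernel (1.2) is lower semicontinuous by Fatou's lemma.

**Lemma 2.1.** *Let $E$ be compact.*

*(a) Replace each grain $G$ by open, possibly empty, sets $G^{(k)}\uparrow G$. Then $K_k\uparrow K$, $u_k(E)\downarrow u(E)$ and $\operatorname{Cap}_k(E)\downarrow\operatorname{Cap}(E)$.*

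*(b) $u(E)\ge\operatorname{Cap}(E)$.*

*Proof.* (a) The first two limits follow from monotone convergence and compactness. If $I_k(\nu_k)\le t$ for all $k$, any weak limit point $\nu$ has $I_j(\nu)\le t$ for all $j$. Hence $I(\nu)\le t$, which gives the third limit.

(b) By (a) we may assume that $\Lambda$ is finite. The variable
$$Y_\nu=\int\frac{\mathbf 1_{y\in U}}{\mathbb P(y\in U)}\,d\nu(y) \tag{2.1}$$
has mean $1$ and second moment $I(\nu)$. By Cauchy–Schwarz, $\mathbb P(Y_\nu>0)\ge1/I(\nu)$. ∎

**Lemma 2.2 (splitting).** *Let $X$ be a compact metric space, and let $\Pi,\Pi_1,\dots,\Pi_r$ be independent Poisson processes with the same finite intensity $\Lambda$. To each point $s$ of their state space assign, measurably, pairwise disjoint open sets $X_1(s),\dots,X_r(s)\subset X$. Then*
$$\mathbb P\Big(X\not\subset\bigcup_j\bigcup_{s\in\Pi}X_j(s)\Big)\le\mathbb P\Big(X\not\subset\bigcup_j\bigcup_{s\in\Pi_j}X_j(s)\Big).$$

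*Proof.* Give $\Pi$ intensity $t\Lambda$ and each $\Pi_j$ intensity $(1-t)\Lambda$. Let $R_t$ be the part of $X$ left uncovered by both families together. The Poisson form of the Margulis–Russo formula [LP, Ch. 19] gives
$$\frac d{dt}\mathbb P(R_t=\emptyset)=\int\Big[\mathbb P\Big(\emptyset\ne R_t\subset\bigcup_jX_j(s)\Big)-\sum_j\mathbb P\big(\emptyset\ne R_t\subset X_j(s)\big)\Big]\Lambda(ds).$$
The events in the sum are disjoint and contained in the first event. So the derivative is nonnegative. ∎

**Lemma 2.3 (Poissonization).** *Let $E\subset\mathbb R^d$ be compact. Let $O_n$ be independent random open sets with $\mathbb P(x\in O_n)\le v_n\le1/2$ for $x\in E$, where $\sum v_n^2<\infty$. Replacing each $O_n$ by a Poisson$(1)$ number of independent copies does not change whether $E$ is almost surely covered.*

*Proof.* First take finitely many sets and replace them one at a time. Condition on everything except the $n$-th set, and suppose that the remaining uncovered set $R\subset E$ is nonempty. One copy fails to cover $R$ with probability $1-a$, where $a=\mathbb P(R\subset O_n)\le v_n$. The Poisson family fails with probability at most $e^{-a}\le1-a+v_n^2$.

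Fix $x\in R$. If the Poisson family covers $R$ but no single copy does, then some copy $O$ contains $x$, and another copy contains the lexicographically first point of $R\setminus O$. The expected number of such ordered pairs is at most $v_n^2$. So the family fails with probability at least $1-a-v_n^2$.

Each replacement therefore multiplies the non-covering probability by a factor in $[1-2v_n^2,1+2v_n^2]$. The products converge to positive finite limits. Compactness gives the result for infinitely many sets. ∎

### Convex geometry

Let $G$ be nonempty, bounded, open and convex, with inradius $r$. Let $\|\cdot\|_G$ be the norm with open unit ball $G-G$. For compact $W$, put
$$G\ominus W=\{x:x+W\subset G\}.$$
Let $B_s$ be the closed ball of radius $s$ about $0$. Then
$$|G\cap(G+h)|\le|G|\,(1-\|h\|_G)_+, \tag{2.2}$$
$$|G\ominus W|\ge|G|\,\Big(1-d(d+1)\sup_{w\in W}\|w\|_G\Big), \tag{2.3}$$
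$$|G\ominus B_s|\ge|G|\,(1-s/r)_+^d\ge|G|\,(1-ds/r)_+ . \tag{2.4}$$

For (2.2), a chord parallel to $h$ has length $l\le|h|/\|h\|_G$ and contributes $(l-|h|)_+$ to the intersection. This also shows that $|G\cap(G+h)|$ is nonincreasing along rays from $0$.

For (2.3), put the centroid at $0$. The classical inclusion $-G\subset dG$ gives $G-G\subset(d+1)G$. Thus $G\ominus W\supset(1-t)G$ whenever $t=(d+1)\sup_W\|\cdot\|_G<1$. The same argument with the incentre at $0$ gives (2.4).

By John's theorem, $G$ lies in a slab of width $2dr$.

An *$\ell^1$-norm* is a norm of the form $\sum_j|\ell_j|$, with finitely many linear forms $\ell_j$. By Auerbach's lemma, every norm on $\mathbb R^d$ satisfies $N\le\|\cdot\|\le dN$ for some $\ell^1$-norm $N$.

## 3. Arbitrary convex grains

A *stationary convex model* is a Poisson process of sets $z+G$ with intensity $dz\,m(dG)$, where $m$ is a $\sigma$-finite measure on bounded open convex sets. Its kernel is $K(x-y)$, where
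$$K(h)=\exp\int|G\cap(G+h)|\,m(dG).$$

**Theorem 3.1.** *For every stationary convex model and every compact convex set $E$ of positive volume,*
$$\frac{|E|^2}{\iint_{E\times E}K(x-y)\,dx\,dy}\le u(E)\le\frac{C\,|E|^2}{\iint_{E\times E}K(x-y)\,dx\,dy}.$$

The lower bound is Lemma 2.1(b). For the upper bound we may assume that $m$ is finite and has finite support. To see this, restrict $m$ to increasing sets of finite measure, replace $G$ by the interior of the convex hull of $G\cap2^{-k}\mathbb Z^d\cap[-k,k]^d$, and use Lemma 2.1(a). All models in this section are of this finite kind.

A *window* is an origin-symmetric compact convex set with nonempty interior. Ellipsoids are centred at $0$.

For a window $W$, replacing every grain $G$ by $G\ominus W$ gives another model of the same kind, the *eroded model*. Its uncovered set is
$$U_W=\{z:\text{no grain contains }z+W\}.$$
Let $K_W$ be its kernel, and put
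$$J(D)=\int_DK,\qquad J_W(D)=\int_DK_W .$$
The kernel $K_W$ decreases as $W$ grows. Eroding by $W$ and then by $M$ is the same as eroding by $W+M$. For windows $D$ and $t\ge1$,
$$J(tD)\le t^dJ(D),\qquad\iint_{D\times D}K(x-y)\,dx\,dy\ge2^{-d}|D|\,J(D). \tag{3.1}$$
The first inequality is monotonicity along rays. The second holds because $D\cap(D+h)\supset(h+D)/2$ for $h\in D$. Both apply to eroded models too.

### 3.1. A random norm

Fix a window $D$. Let $G_1,\dots,G_q$ be the shapes in the model, and put $\lambda_i=m(\{G_i\})|G_i|$. Choose $\ell^1$-norms $N_i$ with $N_i\le\|\cdot\|_{G_i}\le dN_i$. Choose $N_0$ in the same way for the norm with unit ball $D$. For $n\in\mathbb Z_{\ge0}^q$ define
$$N^n=N_0+\sum_{i=1}^qn_iN_i,\qquad w(n)=\prod_{i=1}^q\frac{\lambda_i^{n_i}}{n_i!},\qquad Z(n)=\int_{\mathbb R^d}e^{-N^n}=d!\,|\{N^n\le1\}|,$$
$$S=\sum_nw(n)Z(n),\qquad\pi(n)=\frac{w(n)Z(n)}S.$$
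Since $Z(n)\le Z(0)$, the probability measure $\pi$ is well defined and has all moments.

Put $a=d^2(d+1)$, $b=1/(2a(d+1))$ and $D_n=\{N^n\le b\}$. Then $D_n\subset D$.

**Lemma 3.2.** *We have $cS\le J(D)\le eS$. For every ellipsoid $W$,*
$$J_W(D)\ge cS\,\pi\{n:W\subset D_n\},\qquad J(W)\ge cS\,\pi\{n:D_n\subset W\}.$$

*Proof.* By (2.2), $K\le\exp\sum_i\lambda_ie^{-N_i}$. Also $\mathbf 1_D\le e^{1-N_0}$. Expanding the exponential gives $J(D)\le eS$.

Now let $W$ be an ellipsoid or $\{0\}$. Then
$$K_W(h)=\sum_nw(n)\prod_i\beta_i^{n_i},\qquad\beta_i=\frac{|G_i\ominus(W\cup(W-h))|}{|G_i|}\in[0,1].$$
Let $e_1,\dots,e_d$ be the semi-axis vectors of $W$. Since $\sup_WN_i\le\sum_jN_i(e_j)$, (2.3) gives
$$1-\beta_i\le a\Big(N_i(h)+\sum_jN_i(e_j)\Big).$$
If $W\subset D_n$ and $h\in D_n$, then $\prod_i\beta_i^{n_i}\ge1-\sum_in_i(1-\beta_i)\ge1/2$. Hence
$$K_W\ge\tfrac12\sum_{n:\,W\subset D_n}w(n)\mathbf 1_{D_n},\qquad K\ge\tfrac12\sum_nw(n)\mathbf 1_{D_n}.$$
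Integrate, using $|D_n|=b^dZ(n)/d!$. ∎

**Lemma 3.3.** *Increasing events are positively correlated under $\pi$.*

*Proof.* We use Ginibre's duplication method [Gi]. Extend $Z$ to $[0,\infty)^q$. Then
$$2Z^2\,\partial_i\partial_j\log Z=\iint\big(N_i(h)-N_i(h')\big)\big(N_j(h)-N_j(h')\big)e^{-N^n(h)-N^n(h')}\,dh\,dh'.$$
Substitute $h=x+y$ and $h'=x-y$. For real $s,t$,
$$|s+t|-|s-t|=2\operatorname{sgn}(s)\operatorname{sgn}(t)\min(|s|,|t|),$$
$$e^{-|s+t|-|s-t|}=\min(e^{-2|s|},e^{-2|t|}).$$
Both are positive semidefinite kernels in $(s,t)$. All our norms are $\ell^1$-norms, and sums and products preserve positive semidefiniteness. The integrand is therefore a continuous, integrable, positive semidefinite kernel in $(x,y)$, so its integral is nonnegative.

It follows that $Z(n\vee n')Z(n\wedge n')\ge Z(n)Z(n')$. Since $w$ is a product, $\pi$ satisfies the same inequality. This is the hypothesis of the FKG inequality [FKG]. Apply that inequality on finite boxes and pass to the limit. ∎

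### 3.2. The median ellipsoid

**Proposition 3.4.** *There is $c_1\in(0,1)$ such that, for every model and every window $D$, some ellipsoid $W\subset D$ satisfies*
$$J(W)\ge c_1J(D)\qquad\text{and}\qquad J_W(D)\ge c_1J(D).$$

*Proof.* By John's theorem there are positive definite matrices $Q_n$ with
$$\langle Q_nh,h\rangle\le N^n(h)^2\le d\,\langle Q_nh,h\rangle .$$
They grow at most polynomially in $n$. Since $N^n\ge N_0$, there is $\sigma>0$ with $Q_n\ge\sigma I$ for all $n$.

Put $\varepsilon=1/(4d)$. As with Maronna's scatter estimators [Ma], we minimize
$$F(Q)=\mathbb E_\pi\log\det(Q+Q_n)-(1-\varepsilon)\log\det Q$$
over positive definite $Q$. If $Q$ has eigenvalues $t_j$, then
$$F(Q)\ge\sum_j\big[\log(t_j+\sigma)-(1-\varepsilon)\log t_j\big].$$
Each term is bounded below and tends to infinity as $t_j\to0$ or $t_j\to\infty$. So the minimum is attained, and there $\mathbb E_\pi(Q+Q_n)^{-1}=(1-\varepsilon)Q^{-1}$.

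Choose linear coordinates in which $Q=I$. The matrices $Y_n=I-(I+Q_n)^{-1}$ then satisfy
$$0\le Y_n\le I,\qquad\mathbb E_\pi Y_n=\varepsilon I .$$
In particular $\mathbb E_\pi\operatorname{tr}Y_n=1/4$. With probability at least $1/2$ we have $\operatorname{tr}Y_n\le1/2$, and hence $Q_n\le I$. Thus
$$\pi\{N^n\le\sqrt d\,|\cdot|\}\ge1/2. \tag{3.2}$$

For the opposite bound, put
$$f_n(x)=\min_y\big(N^n(y)^2+|x-y|^2\big)^{1/2}.$$
This function is increasing in $n$, is $1$-Lipschitz in $x$, and is at most $N^n(x)$. Moreover
$$f_n(x)^2\ge\min_y\big(\langle Q_ny,y\rangle+|x-y|^2\big)=\langle Y_nx,x\rangle .$$
For a unit vector $x$, the last quantity lies in $[0,1]$ and has mean $\varepsilon$. With $\delta=\frac12\sqrt{\varepsilon/2}$, it follows that $\pi\{f_n(x)\ge2\delta\}\ge\varepsilon/2$.

By Lemma 3.3, with probability at least $c$ these increasing events hold at all points of a fixed finite $\delta$-net of the unit sphere. Then $f_n\ge\delta$ on the whole sphere. Thus
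$$\pi\{N^n\ge\delta|\cdot|\}\ge c. \tag{3.3}$$

Let $W$ be the ball of radius $b/\sqrt d$ in these coordinates. On the event in (3.2), $W\subset D_n\subset D$. On the event in (3.3), $D_n\subset(\sqrt d/\delta)W$. Lemma 3.2 and (3.1) give both assertions. ∎

### 3.3. A third moment bound

The proof of the next lemma uses volume sampling, in the spirit of [DRVW].

**Lemma 3.5.** *Let $N=\sum_j|\ell_j|$ be a norm on $\mathbb R^d$, and let each $P_j\subset\mathbb R$ have one or two points. Put $\varphi(y)=\sum_j\operatorname{dist}(\ell_j(y),P_j)$. Then*
$$\int e^{-\varphi/3}\le C\int e^{-N}.$$

*Proof.* For $\mathbf j=(j_1,\dots,j_d)$ put $\Delta(\mathbf j)=|\det(\ell_{j_1},\dots,\ell_{j_d})|$. Choose $\mathbf j$ at random with probability proportional to $\Delta(\mathbf j)$. Let $\Gamma_{\mathbf j}$ be the set of points $z$ with $\ell_{j_r}(z)\in P_{j_r}$ for all $r$. It has at most $2^d$ elements.

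Fix $t>0$ and $y$ with $\varphi(y)\le t$. Put $\epsilon_j=\operatorname{dist}(\ell_j(y),P_j)$. Choose $z\in\Gamma_{\mathbf j}$ with $|\ell_{j_r}(y-z)|=\epsilon_{j_r}$ for all $r$. Write $\mathbf j^{r\to i}$ for $\mathbf j$ with $j_r$ replaced by $i$. Cramer's rule gives
$$\Delta(\mathbf j)\,N(y-z)\le\sum_{r=1}^d\sum_i\Delta(\mathbf j^{r\to i})\,\epsilon_{j_r}.$$
The sum of the right side over all $\mathbf j$ is $d\,\varphi(y)\sum_{\mathbf j}\Delta(\mathbf j)$. Hence $\mathbb E\,N(y-z)\le dt$, and $y\in\Gamma_{\mathbf j}+\{N\le2dt\}$ with probability at least $1/2$. Integrating in $y$ gives
$$|\{\varphi\le t\}|\le2^{d+1}(2dt)^d\,|\{N\le1\}|.$$
Integrate this against $\frac13e^{-t/3}\,dt$. ∎

**Proposition 3.6.** *There is $C_1\ge1$ such that, for every model and every window $D$, the volume $V=|U\cap D|$ satisfies*
$$\mathbb EV\cdot\mathbb EV^3\le C_1(\mathbb EV^2)^2 .$$

*Proof.* Let $p=\mathbb P(0\in U)$. We have $\mathbb EV=p|D|$ and, by (3.1), $\mathbb EV^2\ge2^{-d}p^2|D|J(D)$. By Lemma 3.2 it suffices to prove $\mathbb EV^3\le Cp^3|D|S^2$.

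For a shape $G$ and points $x,x',y$, put
$$\Theta_G=3-\frac{|(x-G)\cup(x'-G)\cup(y-G)|}{|G|}.$$
Then $\mathbb P(x,x',y\in U)=p^3\exp\sum_i\lambda_i\Theta_{G_i}$. Let $s=\|x-x'\|_G$ and $t=\min(\|y-x\|_G,\|y-x'\|_G)$. We claim that
$$\Theta_G\le(1-s/3)_++(1-t/3)_+. \tag{3.4}$$
We use (2.2) in three cases.

- If $t\ge1$, the third translate misses the other two. So $\Theta_G\le(1-s)_+$.
- If $t<1$ and $s\ge2$, only one pair of translates meets. So $\Theta_G\le1-t$.
- If $t<1$ and $s<2$, bound the union below by unions of two translates. This gives $2-\Theta_G\ge\max(s/2,t)\ge(s+t)/3$.

This proves (3.4).

Fix $x,x'\in D$. For $0\le i\le q$, let $t_i(y)$ be the sum of $\operatorname{dist}(\ell(y),\{\ell(x),\ell(x')\})$ over the forms $\ell$ that define $N_i$. Then $t_i(y)\le\min(N_i(y-x),N_i(y-x'))$. So (3.4) yields
$$\Theta_{G_i}\le e^{-N_i(x-x')/3}+e^{-t_i(y)/3}.$$
Since $t_0\le2$ on $D$, Lemma 3.5 applied to each norm $N^n$ gives
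$$\int_D\exp\Big(\sum_{i\ge1}\lambda_ie^{-t_i(y)/3}\Big)dy\le e^{2/3}\sum_nw(n)\int e^{-(t_0+\sum_in_it_i)/3}\le CS .$$
The same expansion and a dilation give
$$\int_D\exp\Big(\sum_{i\ge1}\lambda_ie^{-N_i(x-x')/3}\Big)dx'\le e^{2/3}3^dS.$$
Now integrate $\mathbb P(x,x',y\in U)$ first in $y$, then in $x'$, and then in $x$. ∎

### 3.4. The contraction

For a window $W$ define
$$v(W)=\inf\Big\{\frac{u(T)}{|T|}:T\subset W\text{ compact},\ |T|>0\Big\}.$$
This quantity decreases as $W$ grows.

**Proposition 3.7.** *Put $\gamma=1/(8C_1)$ and $C_2=2^{d+2}/\gamma$. If windows $W,M$ satisfy $v(W)J_W(M)\ge C_2$, then*
$$v(W+M)\le(1-\gamma/2)\,v(W).$$

*Proof.* Fix a compact $T\subset W$ with $|T|>0$. Let $\theta$ be the probability that the grains not containing $W$ fail to cover $T$. By independence,
$$u(T)=\theta\,\mathbb P(0\in U_W).$$

Let $F\subset M$ be finite. We apply Lemma 2.2 to $X=T\times F$ and the grains meeting $W+M$. A grain $G$ covers the set $\{(t,z):t+z\in G\}$. Split this set into the following pieces:

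- the piece $T\times\{z\in F:z+W\subset G\}$;
- for each $z\in F$, the piece $(T\cap(G-z))\times\{z\}$ if $z+W\not\subset G$, and the empty set otherwise.

After splitting, the first process leaves uncovered the copies of $T$ indexed by a set with the law of $F\cap U_W$. Each of these copies then escapes being covered with probability $\theta$, independently. Therefore
$$u(T+F)\le\mathbb E\big[1-(1-\theta)^{\#(F\cap U_W)}\big].$$

Now let $F$ be an independent Poisson process on $M$ with intensity $\gamma/|T|$. Averaging over $F$ gives
$$\mathbb E\,u(T+F)\le\mathbb E[1-e^{-Y}],\qquad Y=\frac{\gamma\theta}{|T|}\,|U_W\cap M| .$$
By (3.1) for the eroded model,
$$\mathbb EY=\gamma|M|\frac{u(T)}{|T|},\qquad\frac{\mathbb EY^2}{\mathbb EY}\ge2^{-d}\gamma\,\frac{u(T)}{|T|}\,J_W(M)\ge4 .$$
Let $\mathbb P^*$ have density $Y/\mathbb EY$, so that $\mathbb E^*Y\ge4$. The Paley–Zygmund inequality and Proposition 3.6 for the eroded model give
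$$\mathbb P^*(Y\ge2)\ge\frac{(\mathbb E^*Y)^2}{4\,\mathbb E^*Y^2}=\frac{(\mathbb EY^2)^2}{4\,\mathbb EY\,\mathbb EY^3}\ge2\gamma .$$
The function $(1-e^{-y})/y$ is at most $1$, and at most $1/2$ for $y\ge2$. Hence
$$\mathbb E\,u(T+F)\le\mathbb EY\cdot\mathbb E^*\frac{1-e^{-Y}}Y\le(1-\gamma)\,\gamma|M|\frac{u(T)}{|T|}. \tag{3.5}$$

On the other hand, $g(x)=|M\cap(x-T)|/|T|$ satisfies $0\le g\le1$ and $\int g=|M|$. So
$$\mathbb E|T+F|=\int(1-e^{-\gamma g})\ge(1-\gamma/2)\,\gamma|M|. \tag{3.6}$$
Since $T+F\subset W+M$, we always have $u(T+F)\ge v(W+M)\,|T+F|$. Combine (3.5) and (3.6), use $1-\gamma\le(1-\gamma/2)^2$, and take the infimum over $T$. ∎

### 3.5. Proof of Theorem 3.1

Let
$$R=\sup_Dv(D)J(D),$$
where $D$ ranges over all windows. Since $v(D)\le1/|D|$, we have $R\le K(0)<\infty$. Choose $k=k(d)$ such that
$$2^dc_1^{-1}(1-\gamma/2)^k\le1/2 .$$

Fix a window $D$. Proposition 3.4 gives $W_0\subset D$ with $J(W_0)\ge c_1J(D)$ and $J_{W_0}(D)\ge c_1J(D)$. Given $W_j$, apply the same proposition to the model eroded by $W_j$. It gives an ellipsoid $M_j\subset D$ with
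$$J_{W_j}(M_j)\ge c_1J_{W_j}(D),\qquad J_{W_j+M_j}(D)\ge c_1J_{W_j}(D).$$
Put $W_{j+1}=W_j+M_j/k$. Then $W_k\subset2D$. Since $W_{j+1}\subset W_j+M_j$, induction gives $J_{W_j}(D)\ge c_1^{j+1}J(D)$. By (3.1), for $0\le j<k$,
$$v(W_j)\,J_{W_j}(M_j/k)\ge k^{-d}c_1^{k+1}\,v(2D)J(D).$$

If the right side is less than $C_2$, then $v(2D)J(2D)\le C$.

Otherwise Proposition 3.7 applies at each of the $k$ steps. It gives
$$v(2D)\le v(W_k)\le(1-\gamma/2)^kv(W_0).$$
Since $J(2D)\le2^dc_1^{-1}J(W_0)$, we obtain $v(2D)J(2D)\le R/2$.

Thus $R\le\max(C,R/2)$, and so $R\le C$.

Finally let $E$ be as in the theorem, and put $D=E-E$. Then $|D|\le(d+1)^d|E|$. Let $T\subset D$ be compact. If $x\in U\cap E$, then $z+T$ meets $U$ for every $z\in x-T$, and $x-T\subset E+D$. Taking expectations gives
$$|T|\,u(E)\le|E+D|\,u(T)\le2^d|D|\,u(T).$$
Hence $u(E)\le C|E|\,v(D)\le C|E|/J(D)$. Since $\iint_{E\times E}K(x-y)\,dx\,dy\le|E|J(D)$, the theorem follows. ∎

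## 4. Arbitrary targets

For a stationary convex model put
$$\Phi(s)=\exp\int|G\ominus B_s|\,m(dG).$$
This function is nonincreasing and right-continuous, hence lower semicontinuous. For $0<\kappa\le1$, call the model *$\kappa$-round* if
$$\log K(h)\le\int_0^1\log\Phi(\kappa t|h|)\,dt\qquad\text{for all }h. \tag{4.1}$$

Two classes of models are round.

*Bounded eccentricity.* Suppose each grain has diameter at most $\beta r$, where $r$ is its inradius. Then $\|h\|_G\ge|h|/(\beta r)$. By (2.2) and (2.4), condition (4.1) holds with $\kappa=1/(d\beta)$.

*Rotation invariance.* Suppose $m$ is rotation invariant. If $\xi$ is the unit normal of a slab of width $2dr$ containing $G$, then $\|h\|_G\ge|\langle h,\xi\rangle|/(2dr)$. After a uniform rotation, $|\langle h,\xi\rangle|$ stochastically dominates $ct|h|$, with $t$ uniform on $[0,1]$. The rotational average of $|G\cap(G+h)|$ is therefore at most
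$$|G|\int_0^1\Big(1-\frac{ct|h|}{2dr}\Big)_+dt.$$
By (2.4), condition (4.1) holds with $\kappa=c/(2d^2)$.

**Theorem 4.1.** *In a $\kappa$-round model, every compact set $E$ satisfies*
$$\operatorname{Cap}(E)\le u(E)\le C\kappa^{-d}\operatorname{Cap}(E).$$

We use the following theorem of Lyons [Ly]. Keep the vertices of a finite rooted tree independently. Let $p(Q)>0$ be the probability that $Q$ and all its ancestors are kept. Let $\rho$ be the probability that this happens for at least one leaf. Then some probability measure $\theta$ on the leaves satisfies
$$\sum_{Q,Q'}\frac{\theta(Q)\theta(Q')}{p(Q\wedge Q')}\le\frac2\rho,$$
where $Q\wedge Q'$ is the last common ancestor. Our passage from tree energy to Euclidean energy follows the idea of [PP].

*Proof of Theorem 4.1.* The lower bound is Lemma 2.1(b). For the upper bound, assume $u(E)>0$. Then $\Phi(s)<\infty$ for all $s>0$, since otherwise any given ball of radius $s$ would almost surely lie in a grain.

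Fix a half-open cube containing $E$ and subdivide it dyadically. Let $\delta_j$ be the diameter of the cubes of generation $j$. Each dyadic cube $Q$ satisfies
$$\log\Phi(\operatorname{diam}Q)\le\Lambda\{G:G\supset Q\}<\infty .$$

Let $X$ be the finite set of cubes of generation $n$ that meet $E$. If $E$ is not covered, some member of $X$ is contained in no grain. Group the members of $X$ contained in a grain $G$ according to the maximal dyadic cube of $G$ in which they lie. Apply Lemma 2.2 with these pieces, indexed by the dyadic cubes of generation at most $n$.

The split model is independent percolation on the tree of dyadic cubes meeting $E$. Moreover $G\supset Q$ holds exactly when one cube among $Q$ and its ancestors is maximal in $G$. Hence
$$p(Q)=\exp(-\Lambda\{G:G\supset Q\}).$$
Take the measure $\theta$ given by Lyons's theorem, and place each mass $\theta(Q)$ at a point of $E\cap Q$. This gives a probability measure $\nu_n$ on $E$ with
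$$\iint\Phi(\delta(x,y))\,d\nu_n\,d\nu_n\le2/u(E).$$
Here $\delta(x,y)$ is the diameter of the smallest cube of generation at most $n$ containing both points.

For $0<\alpha\le1$ and $s>0$, we claim that
$$\nu_n^{\otimes2}\{\max(\alpha|x-y|,\delta_n)\le s\}\le C\alpha^{-d}\,\nu_n^{\otimes2}\{\delta(x,y)\le s\}.$$
This is trivial if $s<\delta_n$ or $s\ge\delta_0$. Otherwise choose $j$ with $\delta_j\le s<2\delta_j$. The measure on the right is $\sum\nu_n(Q)^2$, summed over generation $j$. Each such cube is within distance $s/\alpha$ of at most $C\alpha^{-d}$ cubes of that generation. The claim follows from $2\nu_n(Q)\nu_n(Q')\le\nu_n(Q)^2+\nu_n(Q')^2$.

Since $\Phi$ is nonincreasing, integration over its level sets gives
$$\iint\Phi\big(\max(\alpha|x-y|,\delta_n)\big)\,d\nu_n\,d\nu_n\le C\alpha^{-d}/u(E).$$
Let $\nu$ be a weak limit point of $(\nu_n)$. Lower semicontinuity and monotone convergence, as in Lemma 2.1(a), give
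$$\iint\Phi(\alpha|x-y|)\,d\nu\,d\nu\le C\alpha^{-d}/u(E)\qquad(0<\alpha\le1).$$
Finally, $\int_0^1\log t^d\,dt=-d$. So (4.1) and Jensen's inequality imply
$$K(h)\le e^d\int_0^1t^d\,\Phi(\kappa t|h|)\,dt .$$
Therefore $I(\nu)\le C\kappa^{-d}/u(E)$. ∎

## 5. Arbitrary intensities: proof of Theorem 3

### 5.1. Polytopes

The implication (i) ⇒ (ii) is a special case of the following proposition.

**Proposition 5.1.** *Fix linear forms $\ell_1,\dots,\ell_r$. Consider a Poisson process of sets*
$$P_t=\{x:\ell_j(x)<t_j\text{ for all }j\}$$
*with any $\sigma$-finite intensity for $t\in\mathbb R^r$. Then every compact $E$ satisfies*
$$\operatorname{Cap}(E)\le u(E)\le4^r\operatorname{Cap}(E).$$

*Proof.* The upper bound uses Cairoli's iteration of Doob's inequality, a standard tool in multiparameter potential theory [Kh].

Restrict the intensity to increasing bounded sets of finite measure, and round $t$ down to dyadic grids. By Lemma 2.1(a), we may thus assume that the intensity is finite and finitely supported. Points belonging to the same sets $P_t$ may be identified, so we may also assume that $E$ is finite.

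Let $\nu$ minimize the energy on $E$, and put $I=I(\nu)$. Perturbing $\nu$ towards a point mass shows that $\int K(x,y)\,d\nu(y)\ge I$ for every $x\in E$.

Let $\mathbb E^j_s$ be conditional expectation given the Poisson points in $\{t_j>s\}$. By independence on disjoint regions,
$$\mathbb E_x=\mathbb E^1_{\ell_1(x)}\cdots\mathbb E^r_{\ell_r(x)}$$
is conditional expectation given the points in the intersection of these regions, which is $\{t:x\in P_t\}$. Apply Doob's $L^2$ inequality $r$ times to the variable (2.1). This gives
$$\mathbb E\max_{x\in E}(\mathbb E_xY_\nu)^2\le4^rI .$$
On the event $\{x\in U\}$ we have $\mathbb E_xY_\nu=\int K(x,y)\,d\nu(y)\ge I$. Hence $I^2u(E)\le4^rI$. ∎

### 5.2. All other shapes

Suppose that $P$ is not the interior of a polytope. Its closure is the intersection of its supporting half-spaces at smooth boundary points. So for each $m$ there are smooth boundary points $z_1,\dots,z_m$ with distinct outer unit normals $\xi_1,\dots,\xi_m$.

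Choose $\tau<1$ larger than every $\langle\xi_i,\xi_j\rangle$ with $i\ne j$. For small $\epsilon>0$, put
$$y_j=\epsilon\xi_j,\qquad P_i=P-z_i+\epsilon\tau\xi_i .$$
Then $y_i\notin\overline{P_i}$, and by smoothness $y_j\in P_i$ for $j\ne i$. Thicken the $y_j$ to disjoint closed balls with the same incidences, and call these balls *cells*. Call the whole configuration an *$m$-block*. Each of its $m$ sets contains all its cells but one, and misses that one.

Put
$$m_k=16^k,\qquad b_k=2^{m_k+2}/m_k,\qquad p_k=\prod_{j\le k}2^{-(m_j-1)}.$$
Start with a closed ball as the cell of generation $0$. Inside each cell of generation $k-1$, place $b_k$ disjoint translates of one small homothetic copy of the $m_k$-block. Their cells form generation $k$. Let $E$ be the compact set of points lying in a cell of every generation.

Give each set in each block Poisson intensity $\log2$. The sets are then present independently with probability $1/2$.

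*The capacity of $E$ is zero.* The number of blocks of generation $k$ is
$$m_k^{-1}\prod_{j\le k}b_jm_j=2^{-k}/p_k.$$
Two points of $E$ in the same such block share $m_j-1$ sets of each generation $j<k$, and at least $m_k-2$ sets of generation $k$. Their kernel is therefore at least $1/(2p_k)$. By Cauchy–Schwarz, every probability measure on $E$ has energy at least $2^{k-1}$, for every $k$.

*With positive probability $E$ is not covered.* Call a cell of generation $k$ alive if no present set of generation at most $k$ contains it. Inside an alive cell of generation $k-1$, a block has an alive cell whenever exactly one of its sets is present. These events are independent and have probability $m_k2^{-m_k}=4/b_k$.

Given $2^{k-1}$ alive cells of generation $k-1$, the number alive in generation $k$ thus dominates a binomial variable with mean $2^{k+1}$. By Chebyshev's inequality it is at least $2^k$ with probability at least $1-2^{1-k}$. Generation $1$ has at least two alive cells with positive probability, and $\prod_{k\ge2}(1-2^{1-k})>0$. By compactness, $u(E)>0$.

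This proves (ii) ⇒ (i).

### 5.3. Independent centres

Carry out the construction with $P$ a Euclidean ball and $d\ge2$. Let $r_k$ be the radius of the balls of generation $k$, and let $\mathcal Z_k$ be their set of centres. Taking $\epsilon$ and the cells small ensures that $\mathcal Z_k$ misses the cells of generation $k$. We can then choose $r_k\downarrow0$ so fast that balls of radius $r_k$ centred in $\mathcal Z_j$ miss $E$ whenever $j<k$.

Let $\mu$ give mass $(\log2)/n_k$ to each point of $\mathcal Z_k$, with its remaining mass at a distant point. Put $s_k=\sum_{j\ge k}\mu(\mathcal Z_j)$. If the integers $n_k$ grow fast enough, then
$$s_1\le\tfrac12,\qquad\sum_kn_ks_{k+1}<\infty,\qquad\sum_kn_ks_k^2<\infty .$$
Clearly $E\subset\operatorname{supp}\mu$. Let $(\rho_n)$ list each $r_k$ exactly $n_k$ times. For $x\in E$ we have $\mu(B(x,r_k))\le s_k$, which gives the required square summability.

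On balls meeting $E$, the Poissonized model is the model of §5.2 plus an independent process of finite total intensity, at most $\sum_kn_ks_{k+1}$. Its kernel is the one in Theorem 3 and dominates that of §5.2, so $\operatorname{Cap}(E)=0$. The extra process is empty with positive probability, so $u(E)>0$. Lemma 2.3 completes the proof. ∎

## 6. Proofs of Theorems 1 and 2 and of Corollary 4

Put $v_n=|G_n|\le1/2$. A set is almost surely contained in $\mathcal L$ exactly when, for each $n_0$, it is almost surely covered by the sets with $n\ge n_0$. Removing finitely many sets changes $K$ by a bounded factor.

**The case $\sum v_n^2<\infty$.** Let $Q\subset\mathbb T^d$ be a closed cube of diameter less than $1/2$, identified with a cube in $\mathbb R^d$. At most one lift of each covering set meets $Q$. So Poissonizing the sets with $n\ge n_0$ produces on $Q$ the stationary convex model with
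$$m=\sum_{n\ge n_0}\operatorname{law}(G_n).$$
By Lemma 2.3, the two models almost surely cover the same compact subsets of $Q$.

By Theorem 3.1, $Q$ is almost surely covered if and only if $\iint_{Q\times Q}K(x-y)\,dx\,dy=\infty$. Since $K$ is nonincreasing along rays, this is equivalent to $\int_{\mathbb T^d}K=\infty$. Finitely many such cubes cover the torus, which gives Theorem 1.

Theorem 4.1 and Proposition 5.1 give Theorem 2 for compact subsets of such cubes. To pass to an analytic set $A$, we use Choquet's capacitability theorem: the probability that a random closed set meets $A$ is the supremum of the probabilities that it meets compact subsets of $A$. So $A$ is almost surely covered exactly when all its compact subsets of small diameter are. Likewise, by restricting measures, $\operatorname{Cap}(A)=0$ exactly when all these subsets have zero capacity.

**The case $\sum v_n^2=\infty$.** We show that the torus is covered and that all energies are infinite. Fix $n_0$ and put
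$$\Sigma(t)=\sum_{n\ge n_0,\ v_n\ge t}v_n.$$
Since $\int_0^1\Sigma(t)\,dt=\infty$, we have $\Sigma(t)\ge t^{-1/2}$ for arbitrarily small $t$. For such $t$, put $s=t/(4d)$.

By the slab bound in §2, the inradius of $G_n$ is at least $v_n/(2d)$. So (2.4) gives
$$\sum_{n\ge n_0}|G_n\ominus B_s|\ge2^{-d}t^{-1/2}.$$
Cover the torus by $Ct^{-d}$ balls of radius $s$. The probability that one of them lies in no covering set with $n\ge n_0$ is at most $Ct^{-d}\exp(-2^{-d}t^{-1/2})$. This tends to $0$, so $\mathcal L=\mathbb T^d$ almost surely.

Also $K(h)\ge\exp(2^{-d}t^{-1/2})$ for $|h|\le s$. Every probability measure $\nu$ on $\mathbb T^d$ satisfies $\nu^{\otimes2}\{|x-y|\le s\}\ge cs^d$. Letting $t\to0$ gives $I(\nu)=\infty$.

This completes the proofs of Theorems 1 and 2. ∎

**Proof of Corollary 4.** Keeping $C_w$ with probability $q_w$ is the same as giving it Poisson intensity $-\log(1-q_w)$. Apply Proposition 5.1 to each tail $\{|w|\ge n_0\}$, and pass to analytic sets as above. This proves the first assertion.

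Now let $r_w=c\,2^{-\eta|w|}$, and let $x,y$ lie in a fixed compact subset of $(0,1)^d$. Counting lattice points shows that, for large $j$, generation $j$ contributes
$$(2c)^d\prod_{i=1}^d\Big(1-\frac{|x_i-y_i|}{2c\,2^{-\eta j}}\Big)_++O\big(2^{-(1-\eta)j}\big)$$
to $\log K(x,y)$. Summing over $j$ gives
$$K(x,y)\asymp|x-y|^{-\alpha},\qquad\alpha=\frac{(2c)^d}{\eta\log2}.$$
The open cube has zero capacity for this kernel exactly when $\alpha\ge d$. ∎

## References

[AM] R. Anttila, M. Myllyoja, *Dvoretzky covering problem for general measures*, arXiv:2601.11470.

[BS] J. Barral, S. Seuret, *Random sparse sampling in a Gibbs weighted tree*, arXiv:1512.04368.

[BE] H. Biermé, A. Estrade, *Covering the whole space with Poisson random balls*, ALEA 9 (2012).

[Bi] P. Billard, *Séries de Fourier aléatoirement bornées, continues, uniformément convergentes*, Ann. Sci. École Norm. Sup. 82 (1965).

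[DRVW] A. Deshpande, L. Rademacher, S. Vempala, G. Wang, *Matrix approximation and projective clustering via volume sampling*, Theory Comput. 2 (2006).

[Dv] A. Dvoretzky, *On covering a circle by randomly placed arcs*, Proc. Nat. Acad. Sci. USA 42 (1956).

[EH] Y. El Hélou, *Recouvrement du tore $T^q$ par des ouverts aléatoires et dimension de Hausdorff de l'ensemble non recouvert*, C. R. Acad. Sci. Paris 287 (1978).

[FKG] C. Fortuin, P. Kasteleyn, J. Ginibre, *Correlation inequalities on some partially ordered sets*, Comm. Math. Phys. 22 (1971).

[Gi] J. Ginibre, *General formulation of Griffiths' inequalities*, Comm. Math. Phys. 16 (1970).

[Ka] J.-P. Kahane, *Recouvrements aléatoires et théorie du potentiel*, Colloq. Math. 60/61 (1990).

[Kh] D. Khoshnevisan, *Multiparameter Processes*, Springer, 2002.

[LP] G. Last, M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2018.

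[Ly] R. Lyons, *Random walks, capacity and percolation on trees*, Ann. Probab. 20 (1992).

[Ma] R. Maronna, *Robust M-estimators of multivariate location and scatter*, Ann. Statist. 4 (1976).

[PP] R. Pemantle, Y. Peres, *Galton–Watson trees with the same mean have the same polar sets*, Ann. Probab. 23 (1995).

[Sh] L. A. Shepp, *Covering the circle with random arcs*, Israel J. Math. 11 (1972).

[Zh] Y. Zhou, *The higher-dimensional Shepp problem: an exact criterion for random ball coverings of tori*, arXiv:2609.02156.
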